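\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem{rmk}[thm]{Remark}
\newenvironment{announce}[1]{\par\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SU}{\mathcal{SU}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
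\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Chains of vector bundles and stable irrationality]{Chains of vector bundles, wild division
algebras, and stable irrationality from genus three on}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a very general complex curve of genus $g\ge3$. We consider the moduli space of chains
$E_1\to\dots\to E_N$ of stable vector bundles on $C$ with fixed determinants and widely spaced slopes,
and we write $h$ for the greatest common divisor of all the ranks and degrees. This space is
unirational, and it is stably rational if $h=1$. We prove that it is not stably rational, and not even
retract rational, if a prime $p$ divides $h$ exactly once and $N\ge4p^2$. The bound on the genus does
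not depend on $p$. The first example is fibred in products of projective spaces over a power of the
stable locus of the Coble quartic. The obstruction is $p$-adic: a formal group of height three in the
Jacobian produces a point of the moduli space, with values in a large field, which no rational curve
joins to a constant point.
\end{abstract}

\maketitle

\section*{Introduction}

Explicit models of the moduli spaces $\SU_C(r)$ are rare. In genus two, $\SU_C(2)$ is $\PP^3$
\cite{NR69}, while $\SU_C(3)$ is a double $\PP^8$ whose branch locus is dual to the Coble cubic
\cite{Ort05,Ngu07}. In genus three, $\SU_C(2)$ is in general the Coble quartic \cite{NR87}. Behind
these descriptions lies the question of which moduli spaces of bundles with fixed determinant are
rational. King and Schofield proved rationality when the rank and the degree are coprime \cite{KS99},
and Hoffmann carried their method over to bundles with additional structure \cite{Hof07}. Without
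coprimality the moduli space carries a Brauer class, but this class does not extend to a
desingularization \cite{BHH12}, and so gives no obstruction by itself.

We show that coprimality is a real condition in every genus $g\ge3$ and at every prime, for one of the
standard additional structures. A \emph{chain} is a sequence of maps $E_1\to\dots\to E_N$ of vector
bundles. Moduli of chains describe the fixed points of $\CC^*$ on moduli of Higgs bundles, and their
geometry and motives are studied in \cite{AGS06,GHS14}. We fix the ranks and determinants, with slopes
increasing by more than $2g-2$ at each step. Let $\cN$ be the moduli space of chains with stable terms
and nonzero maps, and let $h$ be the greatest common divisor of all the ranks and degrees.

\begin{announce}{Theorem \ref{thm:main}}
Let $C$ be a very general complex curve of genus $g\ge3$. Assume that the prime $p$ divides $h$ exactly
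once and that $N\ge4p^2$. Then the unirational variety $\cN$ is not retract rational, and every
generically finite dominant rational map from a projective space to $\cN$ has degree divisible by $p$.
\end{announce}

For long chains this gives a converse to the King--Schofield criterion.

\begin{announce}{Corollary \ref{cor:iff}}
Let $C$ be very general of genus $g\ge3$, let $h$ be squarefree, and let $N\ge4h^2$. Then $\cN$ is
stably rational if and only if $h=1$.
\end{announce}

This falls short of the question for the Coble varieties themselves. We do not decide the rationality
of the Coble quartic or of the double $\PP^8$, and the method gives nothing in genus two
(Remark \ref{rmk:two}).

A point of $\cN$ over a field $F$ gives a central simple algebra, together with $N$ divisors on $C$
which split it. Over a $p$-adic field, and when the algebra is wildly ramified, we attach to each
divisor an element $s_l$ of the residue field. These elements and the elements $s_l^{p^2}-s_l$ satisfy
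matching linear relations. A degree count on $\PP^1$ shows that the relations prevent the $s_l$ from
moving along a rational curve.

The use of characteristic $p$ to exclude free rational curves is due to Koll\'ar \cite{Kol95}, and so
is the specialization of chains of rational curves over non-closed fields \cite{Kol04}. The wild
algebras below are of the kind studied by Saltman and Kato \cite{Sal80,Kat89}. Our invariant is modelled
on Coleman's description of the Hodge--Tate map by vector extensions \cite{Col84}.

\section{Preliminaries: Chains and Their Moduli}

\subsection{The moduli space of chains}

Let $C$ be a smooth projective curve of genus $g\ge2$ over an algebraically closed field $k$ of
characteristic zero, with Jacobian $J$. For $l=1,\dots,N$ we fix a rank $r_l\ge1$ and a line bundle
$\Lambda_l$ of degree $d_l$, such that
\[
 d_{l+1}/r_{l+1}-d_l/r_l>2g-2,\qquad\text{and we put}\quad h=\gcd(r_1,d_1,\dots,r_N,d_N).
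\]

\begin{dfn}
We denote by $\cN$ the moduli space of chains $E_1\to\dots\to E_N$ in which $E_l$ is stable of rank
$r_l$ and determinant $\Lambda_l$, and every map is nonzero.
\end{dfn}

For such bundles $\Ext^1(E_l,E_{l+1})=0$ and $\Hom(E_l,E_{l+1})\neq0$. Hence $\cN$ is an \'etale locally
trivial fibration over the product of the stable loci $\SU_C(r_l,\Lambda_l)^s$, with fibre
$\prod_l\PP\Hom(E_l,E_{l+1})$. It is smooth and irreducible, and its chains have only scalar
automorphisms.

A variety is \emph{retract rational} if the identity of some dense open subset factors through an open
subset of a projective space. This property is a stable birational invariant, and stably rational
varieties have it.

\subsection{A quotient model}\label{sec:model}

Bolognesi and Brivio describe $\SU_C(r)$ through configurations of points in $\PP^{r-1}$ indexed by a
divisor on $C$ \cite{BB12}. For the Coble quartic this is a fibration in Segre cubics. We need the
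analogous description of $\cN$.

Tensoring by a line bundle changes neither $\cN$ nor $h$. We may therefore assume that
$d_l\ge(2g+1)r_l$, so that each $E_l$ is globally generated and $H^1(E_l)=0$. By Kleiman transversality,
$r_l$ general sections of $E_l$ degenerate along a reduced divisor.

Let $W=k^h$. Let $Q_l$ be the variety of pairs consisting of a reduced divisor $D_l\in|\Lambda_l|$ and a
map $D_l\to\PP(W^{\oplus r_l/h})$. Equivalently, $Q_l$ parametrizes the injections
$W^{\oplus r_l/h}\otimes\OO_C\to E_l$ of vector bundles with cokernel $\OO_{D_l}$. It is smooth and
irreducible. It is rational, because its generic fibre over $|\Lambda_l|$ is a Weil restriction of a
projective space.

The group $\PGL(W)$ acts on $Q=\prod Q_l$, freely on the dense open subset where all the $E_l$ are
stable. After shrinking this subset we obtain a $\PGL(W)$-torsor $Q^\circ\to Y$.

\begin{prop}\label{prop:model}
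The varieties $\cN$ and $Y$ are stably birational. In particular $\cN$ is unirational, and it is stably
rational if $h=1$.
\end{prop}

\begin{proof}
Let $Z$ parametrize a chain of $\cN$ together with an $h$-dimensional subspace of
$\bigoplus_lH^0(E_l)^{\oplus r_l/h}$. The scalars of $\mathrm{GL}(W)$ act trivially on the vector bundle
$\bigoplus_l\Hom(E_l,E_{l+1})$ over $Q^\circ$. This bundle therefore descends to $Y$, and its total space
is birational to $Z$.

The generic fibre of $Z\to\cN$ is a twisted Grassmannian of $h$-planes. Scalar automorphisms of a chain
act with weight one on a fibre of $E_l$ and on $H^0(E_l)$. So the index of the twisting Brauer class
divides $r_l$ and $d_l-r_l(g-1)$ for each $l$, and hence divides $h$. The twisted Grassmannian thus has
a rational point, and is rational.
\end{proof}

Let $F$ be an extension of $k$. A point of $Y(F)$ gives a $\PGL_h$-torsor, hence a central simple
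algebra of degree $h$, and an $F$-point of the corresponding twisted form of $Q$. An $F$-point of this
twisted form consists of \'etale divisors $D_l\in|\Lambda_l|(F)$ and of maps from the $D_l$ to
Severi--Brauer varieties in the class of the algebra. In particular \emph{every residue field of $D_l$
splits the algebra}.

We choose $M_l$ with $M_l^{d_l}\cong\Lambda_l$, and map $C$ to $J$ by $c\mapsto\OO(c)\otimes M_l^{-1}$.
With $L_l=\OO(D_l)$, the divisor $D_l$ becomes a point
\begin{equation}\label{eq:points}
 x_l\in J(L_l),\qquad \Tr_{L_l/F}\,x_l=0.
\end{equation}
Here $\Tr$ denotes the sum of the conjugates of a point of a commutative group.

\section{A $p$-adic Invariant of Divisors Splitting an Algebra}

\begin{notation}
From now on $k$ is an algebraically closed complete extension of $\mathbb{Q}_p$ with residue field
$\Fb$ and $|k^*|=\mathbb{R}_{>0}$. We choose it with the cardinality of the continuum, so that it is
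abstractly isomorphic to $\CC$. We write $\OO_F$, $\mm_F$ and $\bar F$ for the valuation ring, the
maximal ideal and the residue field of a valued field $F$. We fix $\eta,\pi,\varepsilon\in k$ with
\[
 \eta^2=p,\qquad \pi^{p^3-p}=\eta,\qquad \varepsilon=\pi^{p^3-1}.
\]
Then
\begin{equation}\label{eq:sizes}
 |p|<|\pi\varepsilon|<|\varepsilon|<|\eta|<|\pi|^p<1.
\end{equation}
Finally, we put $m=p^2-1$ and $\phi(s)=s^{p^2}-s$.
\end{notation}

\subsection{The choice of the curve}\label{sec:curve}

Let $G_0$ be the one-dimensional formal group of height $3$ over $\Fb$. Every principally
quasi-polarized $p$-divisible group over $\Fb$ comes from a principally polarized abelian variety
\cite[Theorem 1.6]{VW13}. So there is a principally polarized abelian threefold $B_0$ with
$B_0[p^\infty]=G_0\times G_0^\vee$.

We identify $H^1_{\mathrm{dR}}(B_0)$ with the Dieudonn\'e module of $B_0[p]$ \cite{Oda69}. The summand
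belonging to $G_0$ has a basis $e,\mathsf Fe,\mathsf F^2e$. Its Hodge line is spanned by $\mathsf F^2e$,
and also by $\mathsf Ve$.

The class $e$ is given by an extension $\cG_0$ of $B_0$ by $\Ga$, with an invariant form $\varpi_0$
restricting to $ds$ on $\Ga$ \cite{MM74}. The class $\alpha\in H^1(B_0,\OO)$ of this extension is the
image of $e$, so that $\mathsf F^2\alpha=0$. Hence there is a unique homomorphism
$\chi_0:\cG_0\to\Ga$ extending $s\mapsto s^{p^2}$. The invariant forms $d\chi_0$ and $\mathsf C\varpi_0$,
where $\mathsf C$ is the Cartier operator, come from $B_0$. Up to sign they are $\mathsf F^2e$ and
$\mathsf Ve$. We rescale $e$ so that
\begin{equation}\label{eq:cartier}
 \mathsf C\varpi_0=d\chi_0 .
\end{equation}

Let $R=W(\Fb)[\eta]$, so that $R/p=\Fb[\eta]/(\eta^2)$. By Grothendieck--Messing theory \cite{Mes72},
the line spanned by $\mathsf F^2e-\eta e$ defines a deformation of $G_0$ over $R/p$. We lift it to a
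formal group $G$ over $R$. By the Serre--Tate theorem, $G\times G^\vee$ is the $p$-divisible group of a
principally polarized abelian scheme lifting $B_0$. Let $\cB$ be the product, over $\OO_k$, of this
abelian scheme with $g-3$ elliptic curves having good reduction and defined over $R$. By construction,
the image of $e$ in $H^1(\cB\otimes\OO_k/p,\OO)$, which we still call $\alpha$, satisfies
\begin{equation}\label{eq:alpha}
 \mathsf F^2\alpha=\eta\,\alpha .
\end{equation}

\begin{lem}\label{lem:curve}
There is a curve $C$ of genus $g$ over $k$, whose moduli point is generic over $\mathbb{Q}$, and whose
Jacobian extends to an abelian scheme $\cJ$ over $\OO_k$ isomorphic to $\cB$ modulo $p^3$.
\end{lem}

\begin{proof}
A principally polarized abelian threefold over $k$ is a product of Jacobians \cite{OU73}. So $\cB_k$ is
the Jacobian of a stable curve of compact type. Curves which are generic over $\mathbb{Q}$ occur
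arbitrarily close to this one, for the topology of $k$. In a fine moduli scheme of principally polarized
abelian varieties, the $\OO_k$-points congruent to a given one modulo $p^3$ form an open set of
$k$-points. The lemma follows.
\end{proof}

We fix this curve. Lifting $\alpha$ to $H^1(\cJ,\OO)$, we obtain an extension
\[
 0\to\Ga\to\cG\to\cJ\to0
\]
over $\OO_k$. By \eqref{eq:alpha} there is a homomorphism
\begin{equation}\label{eq:chi}
 \chi:\cG\otimes\OO_k/p\to\Ga,\qquad \chi(s)=s^{p^2}-\eta s\ \text{ on }\Ga .
\end{equation}
Modulo $\eta$, the pair $(\cG,\chi)$ is pulled back from $(\cG_0,\chi_0)$. We choose an invariant form
$\varpi$ on $\cG$ which restricts to $ds$ and agrees with $\varpi_0$ modulo $\eta$. By
\eqref{eq:cartier}, the form $\varpi_0-\chi_0^{p-1}d\chi_0$ is killed by $\mathsf C$, so it is locally
exact. Near each point of the special fibre of $\cG$ we can thus lift $\chi$ to a function and find a
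function $f$ such that
\begin{equation}\label{eq:form}
 \varpi\equiv\chi^{p-1}d\chi+df \pmod{\eta\,\Omega^1_{\cG/\OO_k}} .
\end{equation}
All this applies equally with $\cB$ in place of $\cJ$, and the two extensions agree modulo $p$.

\subsection{Wild algebras}

We call \emph{standard} a finite unramified extension $F$ of the completion of a field
$k(t_1,\dots,t_n)$ for the Gauss norm. The derivations $\partial_i=\partial/\partial t_i$ preserve
$\OO_F$. The $t_i$ are \'etale coordinates on $\OO_F/\eta$, and Frobenius is onto on $\OO_k/\eta$.
Hence an element of $\OO_F/\eta$ killed by all the $\partial_i$ is a $p$-th power.

\begin{dfn}
A central simple algebra $A$ of degree $p$ over a standard field $F$ is \emph{wild} if
$|\Trd z|^p\le|\eta|^p\,|\Nrd z|$ for every $z\in A$.
\end{dfn}

An idempotent of rank one violates this inequality, so $A$ is a division algebra. Its valuation is
$|z|=|\Nrd z|^{1/p}$, with ring $\OO_A$, and $\Trd\OO_A\subset\eta\OO_F$. We say that an \'etale algebra
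splits $A$ if each of its factors does.

\begin{lem}\label{lem:wild}
Let $A$ be wild.
\begin{enumerate}
\item The map $\Nrd:\OO_A\to\OO_F/\eta$ is a ring homomorphism.
\item Let $L$ be an \'etale $F$-algebra splitting $A$, and let $y\in\OO_L$. There is $z\in\OO_A$ with
\[
 \Trd z=\tr y,\qquad \Nrd z\equiv\frac{\tr(y^p)-(\tr y)^p}{p}\pmod\eta .
\]
In particular $\tr\OO_L\subset\eta\OO_F$. If $L\subset A$, one may take $z=y$.
\end{enumerate}
\end{lem}

\begin{proof}
For $X\in M_j(\OO_A)$ put $n(X)=(\Trd(X^p)-(\Trd X)^p)/p$. The mixed words in the expansion of
$(X+X')^p$ fall into cyclic orbits of size $p$, and their reduced traces lie in $\eta\OO_F$. Hence $n$ is
additive modulo $\eta$.

For $z\in\OO_A$, Newton's identities show that the coefficients $\sigma_1,\dots,\sigma_{p-1}$ of the
reduced characteristic polynomial lie in $\eta\OO_F$, and then that $n(z)\equiv\Nrd z\pmod\eta$. This
proves (1). Since $n$ vanishes on a matrix whose only nonzero entry is off the diagonal, we also get
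$n(X)\equiv\Nrd(\sum_iX_{ii})$.

In (2), $L$ embeds in some $M_j(A)$ as a maximal \'etale subalgebra, so that $\Trd$ restricts to $\tr$.
The element $y$ is integral, and therefore preserves a free $\OO_A$-lattice. In a basis of this lattice
it is a matrix $X\in M_j(\OO_A)$, and we take $z=\sum_iX_{ii}$.
\end{proof}

\begin{lem}\label{lem:trace}
Let $L$ be an \'etale $F$-algebra and let $y,y'\in\OO_L$. Then $\tr(y\,\partial_iy')\in\OO_F$.
\end{lem}

\begin{proof}
Take a basis of $L$ in which the matrices $X,X'$ of $y,y'$ are integral. In coordinates, $\partial_i$
acts on $L$ as $\partial_i+\Gamma$ for some matrix $\Gamma$. So the matrix of $\partial_iy'$ is
$\partial_iX'+[\Gamma,X']$. As $X$ and $X'$ commute, $\tr(X[\Gamma,X'])=0$. The remaining term
$\tr(X\,\partial_iX')$ is integral.
\end{proof}

\subsection{The invariant}

Let $A$ be wild over $F$, let $L$ be an \'etale algebra splitting $A$, and let $x\in J(L)=\cJ(\OO_L)$
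have trace zero. We lift $x$ to $\tilde x\in\cG(\OO_L)$ and put
\[
 \theta(x)=\Tr_{L/F}\,\tilde x\in\Ga(\OO_F)=\OO_F .
\]
A change of lift alters $\theta(x)$ by an element of $\tr\OO_L$. So $\theta(x)$ is well defined modulo
$\eta$.

\begin{prop}\label{prop:theta}
Let $\theta=\theta(x)$. There is $z\in\OO_A$ with
\[
 \Nrd z\equiv\theta\pmod\eta,\qquad \Trd z\equiv\theta^{p^2}-\eta\theta\pmod p .
\]
\end{prop}

\begin{proof}
On each factor of $\OO_L$, the point $\tilde x$ lies in an open set where \eqref{eq:form} holds. Put
$y=\chi(\tilde x)\in\OO_L$, and let $z_0$ be attached to $y$ by Lemma \ref{lem:wild}. Since $\chi$ is a
homomorphism modulo $p$, \eqref{eq:chi} gives
\[
 \Trd z_0=\tr y\equiv\theta^{p^2}-\eta\theta\pmod p .
\]
The form $\varpi$ is invariant and restricts to $ds$, so $d\theta=\tr(\tilde x^*\varpi)$. By
\eqref{eq:form} and Lemmas \ref{lem:wild} and \ref{lem:trace},
\begin{equation}\label{eq:dtheta}
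 \partial_i\theta\equiv\tr(y^{p-1}\partial_iy)+\partial_i\tr f(\tilde x)
 \equiv\partial_i\Nrd z_0\pmod\eta .
\end{equation}
Hence $\theta\equiv\Nrd z_0+c^p\pmod\eta$ for some $c\in\OO_F$. The element $z=z_0+c$ has the required
properties.
\end{proof}

Suppose that $|\theta|\le|\pi|^p$, and let $s\in\bar F$ be the reduction of $\theta/\pi^p$. We call $s$
the \emph{residual invariant} of $x$. By \eqref{eq:sizes}, the element $u=z/\pi$ lies in $\OO_A$, its
reduced trace lies in $\varepsilon\OO_F$, and
\begin{equation}\label{eq:u}
 \overline{\Nrd u}=s,\qquad \overline{\varepsilon^{-1}\Trd u}=\phi(s).
\end{equation}

\begin{cor}\label{cor:relations}
Let $x_1,\dots,x_N$ be such points for the same wild algebra $A$, with residual invariants
$s_1,\dots,s_N$. Assume that $1,s_1,\dots,s_m$ are linearly independent over $\bar F^p$. Then:
\begin{enumerate}
\item[(a)] the $s_l$ lie in a subfield of $\bar F$ of degree $p^2$ over $\bar F^p$;
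\item[(b)] if $c_l\in\bar F$ and $\sum c_l^ps_l\in\bar F^p$, then $\sum c_l\phi(s_l)=0$.
\end{enumerate}
\end{cor}

\begin{proof}
Choose $u_l$ as in \eqref{eq:u}. The ring homomorphism $\overline{\Nrd}:\OO_A\to\bar F$ is the $p$-th
power map on $\OO_F$. The hypothesis therefore says that $1,u_1,\dots,u_m$ is an orthonormal basis of
$A$. The image of $\overline{\Nrd}$ is the field required in (a).

Since $\Trd1=p$, we also get $|\Trd u|\le|\varepsilon||u|$ for all $u\in A$. Suppose that
$\sum c_l^ps_l=c_0^p$, and lift the $c_l$ to $\OO_F$. Then $|\sum c_lu_l-c_0|<1$, so the reduced trace of
this element lies in $\varepsilon\mm_F$. This is (b).
\end{proof}

\subsection{A special point}\label{sec:special}

We now produce residual invariants which are as general as Corollary \ref{cor:relations} allows. Let
$I=\{0,\dots,p-1\}^2$ and $*=(p-1,0)\in I$. For $\nu=(i,j)$ we write $\beta_\nu=a^ib^j$. Let $F_0$ be
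the Gauss completion of the field
\[
 k(a,\,b,\,\xi_{l\nu}\ :\ 1\le l\le N,\ \nu\neq *).
\]
The reductions of these variables are denoted by the same letters.

Choose $\lambda\in k$ with $(-\lambda)^{p-1}=p/\varepsilon$, and a primitive $p$-th root of unity
$\zeta$. Let $A$ be the symbol algebra over $F_0$ given by
\[
 \mathbf i^p=1+\lambda^pa,\qquad \mathbf j^p=b,\qquad \mathbf{ji}=\zeta\,\mathbf{ij},
\]
and put $\mathbf x=(\mathbf i-1)/\lambda$. We have $|\lambda|<1$ and
$|(\zeta-1)/\lambda|^{p-1}=|p\lambda^{1-p}|=|\varepsilon|<1$. The relations
\[
 \mathbf x^p=a-\sum_{0<i<p}\binom pi\lambda^{i-p}\mathbf x^i,\qquad
 \mathbf{jx}=\Bigl(\zeta\mathbf x+\frac{\zeta-1}{\lambda}\Bigr)\mathbf j
\]
show that the $\mathbf x^i\mathbf j^j$, for $(i,j)\in I$, span an order whose reduction is the field
$\bar F_0(a^{1/p},b^{1/p})$. They thus form an orthonormal basis of $A$.

The reduced trace of $\mathbf x^i\mathbf j^j$ is zero if $j\neq0$, and is $p(-\lambda)^{-i}$ if $j=0$.
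It equals $\varepsilon$ for $(i,j)=*$, and is smaller in absolute value otherwise. So $A$ is wild. It
stays wild over every standard extension whose residue field is separable over $\bar F_0$.

\begin{prop}\label{prop:special}
Assume that $p$ divides $h$. There is a finite unramified extension $F$ of $F_0$, with residue field
$\kappa$, such that every dense open subset of $Y$ has an $F$-point with the following properties. Its
Brauer class is that of $A$, and the points \eqref{eq:points} have residual invariants
\begin{equation}\label{eq:generic}
 s_l=\sum_{\nu\in I}\xi_{l\nu}^{\,p}\,\beta_\nu,\qquad\text{where }\ \xi_{l*}=\phi(s_l).
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: points of $\cB$.} Choose a coordinate $T$ on $G\subset\widehat{\cB}$, and a pointed
formal section $\gamma(T)$ of the extension $\cG$ over $G$. The form $d\chi_0$ spans the cotangent line
of $G_0$. So we can normalize $T$ to have $\chi(\gamma(T))=T+O(T^2)$.

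The sum of $T_1,\dots,T_p$ in $G$ is a power series in their elementary symmetric functions:
\[
 \Sigma=\sigma_1+\Phi(\sigma_p)+\Sigma' .
\]
Here each monomial of $\Sigma'$ is divisible by some $\sigma_j$ with $j<p$, and has degree at least $2$
in the $T_i$. Setting all the $T_i$ equal gives $\Phi(T^p)\equiv[p](T)\pmod p$. Modulo $\eta$ the group
$G$ is $G_0$, which has height $3$. Hence $\Phi(T)\in(\eta T,\,T^{p^2})$.

Take $\xi_{l*}$ as an unknown, and evaluate $\Sigma$ on the reduced characteristic polynomial of
\[
 Z_l=\pi u_l,\qquad u_l=\sum_{\nu=(i,j)\in I}\xi_{l\nu}\,\mathbf x^i\mathbf j^j .
\]
We have $|\sigma_j|\le|\varepsilon\pi^j|$ for $j<p$, and $\sigma_p/\pi^p$ reduces to
$s_l=\sum\xi_{l\nu}^p\beta_\nu$. So $\Sigma/\pi\varepsilon$ is a restricted power series in $\xi_{l*}$
with integral coefficients. Its reduction is $\xi_{l*}+P(s_l)$ for a polynomial $P$ over $\Fb$, and the
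derivative of this reduction is $1$. By Hensel's lemma we can solve $\Sigma=0$, for all $l$, in a finite
unramified extension $F$. Then $L'_l=F(Z_l)\subset A_F$ has degree $p$, and $Z_l$ is the coordinate of a
point of $\cB(L'_l)$ of trace zero.

Its invariant $\theta_l$, computed with the lift $\gamma(Z_l)$, is a power series in the $\sigma_j$ with
coefficients in $\OO_k$ and no constant term. So $\theta_l/\pi^p$ is integral and reduces to $cs_l$ for
some $c\in\Fb$. In \eqref{eq:dtheta} we may take $z_0=\chi(\gamma(Z_l))$, which gives $c\,ds_l=ds_l$. As
$s_l\notin\kappa^p$, we get $c=1$.

An element of $\OO_A$ is determined modulo the maximal ideal by the reduction of its reduced norm. Hence
\eqref{eq:u} holds for $u_l$, and this says that $\xi_{l*}=\phi(s_l)$ in $\kappa$.

\textbf{Step 2: points of $\cJ$.} Choose a point of $\cJ(\OO_{L'_l})$ congruent modulo $p^3$ to the one
just built. Its trace is zero modulo $p^3$. By means of the logarithm, we write this trace as $py$ with
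$y\in\cJ(\OO_F)$ zero modulo $p^2$. Subtracting $y$, we obtain $x'_l\in J(L'_l)$ of trace zero. It is
congruent to the point of Step 1 modulo $p$, so it has the same invariant.

\textbf{Step 3: a point of $Y$.} The line bundle $M_l^{d_l/p}\otimes x'_l$ on $C_{L'_l}$ is very ample.
A general divisor of its linear system is reduced, with pairwise disjoint conjugates over $F$. It
therefore maps isomorphically onto a divisor $D_l\in|\Lambda_l|(F)$. The residue fields of $D_l$ contain
$L'_l$, so they split $A$. By transitivity of traces, the point $x_l$ of \eqref{eq:points} has the same
invariant as $x'_l$.

The $D_l$ thus come from an $F$-point of the form of $Q$ twisted by $M_{h/p}(A)$. This variety is smooth
and geometrically irreducible, and $F$ is complete. So every neighbourhood of our point is Zariski
dense. In a small neighbourhood, the algebras $\OO(D_l)$ are constant up to isomorphism and the $x_l$
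are constant modulo $p$. It remains to choose a point of this neighbourhood lying over the given open
subset of $Y$.
\end{proof}

\section{Rational Curves in Characteristic $p$}

In this section $\kappa$ is a finite separable extension of $\Fb(a,b,\xi_{l\nu}:\nu\neq*)$ containing
elements $s_l$ and $\xi_{l*}$ as in \eqref{eq:generic}. We assume that $N\ge4p^2$. For a vector $v$, we
write $v^{[p]}$ for the vector of the $p$-th powers of its coordinates.

\subsection{The rigidity statement}

Put $\xi_\nu=(\xi_{l\nu})_l\in\kappa^N$. The derivations $\partial/\partial\xi_{l\nu}$, for $\nu\neq*$,
kill every $s_{l'}$, and hence kill the vector $\xi_*$.

List the nonzero elements of $I$ as $\nu_1,\dots,\nu_m=*$. Applying
$\prod_{l<m}\partial/\partial\xi_{l\nu_l}$ to $\det(\xi_{l\nu_j})_{l,j\le m}$ gives $\phi(s_m)\neq0$. So
this determinant is nonzero. In particular the vectors $\xi_\nu$, for $\nu\ne0$, are linearly
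independent, and
\begin{equation}\label{eq:indep}
 1,s_1,\dots,s_m\ \text{ are linearly independent over }\kappa^p .
\end{equation}

\begin{prop}\label{prop:rigid}
Let $S_1,\dots,S_N\in\kappa(\tau)$ be regular at $\tau=0$, with $S_l(0)=s_l$. Assume that they satisfy
\textup{(a)} and \textup{(b)} of Corollary \ref{cor:relations} in the field $\kappa(\tau)$. Then
$S_l=s_l$ for all $l$.
\end{prop}

We first attach a vector bundle to $S=(S_l)$. Put $K=\kappa(\tau)$. The elements $a$, $b$, $\tau$ and
$\xi_{l\nu}$ ($\nu\neq*$) form a $p$-basis of every local ring of $\mathbb{A}^1_\kappa$. We expand
\[
 S=\sum_\beta\beta\,v_\beta^{[p]},\qquad v_\beta\in K^N,
\]
where $\beta$ runs over the monomials in this $p$-basis with exponents less than $p$. Let $V\subset K^N$
be the span of the $v_\beta$ with $\beta\neq1$.

The annihilator of $V$ consists of the $(c_l)$ with $\sum c_l^pS_l\in K^p$. Hence $\dim V\le m$ by (a),
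and the vector $\phi(S)=(\phi(S_l))_l$ lies in $V$ by (b). The vectors $v_\nu=v_{\beta_\nu}$ are regular
at $0$, with $v_\nu(0)=\xi_\nu$. So those with $\nu\neq0$ form a basis of $V$.

Let $\cM\subset\cV\subset\OO^N$ be the subbundles on $\PP^1_\kappa$ with generic fibres
$K\phi(S)\subset V$. Let $\delta$ be the degree of the polar divisor of the vector $S$.

\begin{lem}\label{lem:degrees}
We have $\deg\cV\ge-p\delta$ and $\deg(\cV/\cM)\ge(p^2-p)\delta$.
\end{lem}

\begin{proof}
The order of a vector at a closed point is the least order of its coordinates. Put
$w=\bigwedge_{\nu\neq0}v_\nu$, so that $\deg\cV=\sum_P\ord_P(w)\deg P$. We claim that, for $c\in\Fb^N$
and $n\in\mathbb{Z}$,
\begin{equation}\label{eq:order}
 \ord_P(S-c)\ge n\quad\Longrightarrow\quad\ord_P(w)\ge pn-\lceil n/p\rceil .
\end{equation}

Let $K'$ be the field in (a), let $\mathfrak o$ be the local ring at $P$, and put
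$\mathfrak o'=\mathfrak o\cap K'$. This is a discrete valuation ring, free of rank $p^2$ over
$\mathfrak o^p$, with ramification index $1$ or $p$. Taking the coefficients of the $\beta_\nu$, for
$\nu\neq0$, defines a $K^p$-linear map $K'/K^p\to(K^p)^m$. It sends $\mathfrak o'$ into
$(\mathfrak o^p)^m$. This remains true at $P=\infty$, since replacing $\tau$ by $1/\tau$ does not change
these coefficients.

The $S_l-c_l$ lie in the lattice $\mathfrak a=\{y\in K':\ord_Py\ge n\}$. We measure indices of lattices
by lengths over $\mathfrak o^p$, allowing negative values. The index of $\mathfrak a$ in $\mathfrak o'$
is $p^2\lceil n/p\rceil$ or $pn$, according to the ramification index, so it is at least $pn$. The index
of $\mathfrak a\cap K^p$ in $\mathfrak o^p$ is $\lceil n/p\rceil$. Thus, in $K'/K^p$, the image of
$\mathfrak a$ has index at least $pn-\lceil n/p\rceil$ in the image of $\mathfrak o'$. The determinant
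of the images of any $m$ of the $S_l$ therefore has $\mathfrak o^p$-valuation at least
$pn-\lceil n/p\rceil$. These determinants are the $p$-th powers of the coordinates of $w$, which proves
\eqref{eq:order}.

At a pole of $S$ of order $n$, the vector $\phi(S)$ has a pole of order $p^2n$, while
$\ord_P(w)\ge-pn$. At a zero of $\phi(S)$ of order $n$, we have $\ord_P(S-c)\ge n$ for some
$c\in\mathbb{F}_{p^2}^N$, and so $\ord_P(w)\ge n$. Elsewhere $w$ is regular. If $\delta_0$ is the degree
of the divisor of zeros of $\phi(S)$, we find
\[
 \deg\cV\ge\delta_0-p\delta,\qquad \deg\cM=\delta_0-p^2\delta. \qedhere
\]
\end{proof}

\subsection{The second fundamental form}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Let $\cV^{[p]}\subset\OO^N$ be the Frobenius pull-back of $\cV$. Let $\cQ$ be the quotient of $\OO^N$ by
the saturation of $\cV+\cV^{[p]}$. Since $\cV\cap\cV^{[p]}$ has degree at most $0$,
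Lemma \ref{lem:degrees} gives
\begin{equation}\label{eq:Q}
 \deg\cQ\le p(p+1)\delta,\qquad \operatorname{rank}\cQ\ge N-2m\ge2p^2+2 .
\end{equation}

Extend a derivation $\partial$ of $\kappa$ by $\partial\tau=0$. It preserves $\OO_{\PP^1}$, and
$v\mapsto\partial v$ induces an $\OO$-linear map $\cV\to\cQ$. This map kills $\cM$, because
\[
 \partial\phi(S)=-\partial S=-\sum_{\beta\neq1}(\partial\beta)\,v_\beta^{[p]}
\]
lies in the generic fibre of $\cV^{[p]}$. We obtain a global section of
$\mathcal{H}om(\cV/\cM,\cQ)$.

At $\tau=0$, the fibre of $\cM$ is spanned by $\xi_*$. The fibre of $\cV/\cM$ has as a basis the
$\xi_\nu$ with $\nu\neq0,*$, and our section sends $\xi_\nu$ to the class of $\partial\xi_\nu$. For
$\partial=\partial/\partial\xi_{l\nu}$, it sends $\xi_\nu$ to the class of the $l$-th coordinate vector
and kills the other basis vectors. So $\mathcal{H}om(\cV/\cM,\cQ)$ is generated by its global sections
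at $\tau=0$, and has nonnegative degree. The slope of $\cQ$ is thus at least that of $\cV/\cM$. By
\eqref{eq:Q} and Lemma \ref{lem:degrees},
\[
 \frac{p(p+1)}{2p^2+2}\,\delta\ \ge\ \frac{p(p-1)}{p^2-2}\,\delta .
\]
But $(p+1)(p^2-2)<(p-1)(p+1)^2\le(p-1)(2p^2+2)$. Hence $\delta=0$, and $S$ is constant.
\end{proof}

\section{The Irrationality of the Moduli of Chains}

\subsection{Following a rational curve}

Let $F$ be a standard field. For $\rho>0$, let $F_\rho$ be the completion of $F(\tau)$ for the Gauss
norm $|\cdot|_\rho$ of radius $\rho$. Since $|k^*|=\mathbb{R}_{>0}$, this field is standard, and its
residue field is purely transcendental over $\bar F$. For $f\in F(\tau)$, the function
$\rho\mapsto|f|_\rho$ is continuous.

\begin{lem}\label{lem:cont}
Let $L$ be an \'etale $F(\tau)$-algebra, let $x\in J(L)$ have trace zero, and let $\rho_0>0$. There is
$\theta^*\in F(\tau)$ with the following property. If $\rho$ is close enough to $\rho_0$ and
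$L\otimes F_\rho$ splits a wild algebra, then the invariant $\theta(\rho)$ of $x$ over $F_\rho$
satisfies $|\theta(\rho)-\theta^*|_\rho<|\pi|^p$.
\end{lem}

\begin{proof}
The lifts of $x$ to $\cG(L)$ form a torsor under $L$, which is dense in $L\otimes F_{\rho_0}$. We choose
a lift $\tilde x$ which is integral at all the places above $\rho_0$, and put $\theta^*=\Tr\tilde x$.

A point of $\cG$ over a complete field is the sum of an integral point and of some $c\in\Ga$. The number
$\max(1,|c|)$ is the inverse of the model norm of the section at infinity, in the $\PP^1$-bundle over
$\cJ$ compactifying $\cG$. It is thus a continuous function on the Berkovich space of $\cG_k$
\cite{Ber90}.

Fix $t>1$ with $t|\eta|<|\pi|^p$. Finite maps of analytic curves are closed. So, for $\rho$ close to
$\rho_0$, the point $\tilde x$ differs from an integral lift by an element $c\in L\otimes F_\rho$ with
$|c|\le t$. Lemma \ref{lem:wild} gives $|\tr c|\le t|\eta|$.
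\end{proof}

\begin{prop}\label{prop:stuck}
Assume that $p$ divides $h$ exactly once and that $N\ge4p^2$. Let $y\in Y(F)$ be a point as in
Proposition \ref{prop:special}. Then no rational map $\PP^1_F\dashrightarrow Y_F$, defined at $0$ and
$\infty$, sends $0$ to $y$ and $\infty$ to a point of $Y(k)$. The same holds over every finite unramified
extension of $F$.
\end{prop}

\begin{proof}
An unramified extension preserves the properties of $y$, so it is enough to treat $F$. Let $\theta_l\in F$
be the invariants of $y$, and suppose that such a map exists. It gives a point of $Y(F(\tau))$. The
$p$-primary part of its Brauer class is represented by an algebra $A_\tau$ of degree $p$, which is split
by the algebras $L_l$ of \eqref{eq:points}.

We call $\rho$ \emph{good} if $A_\rho=A_\tau\otimes F_\rho$ is wild and the invariants over $F_\rho$
satisfy $|\theta_l(\rho)-\theta_l|_\rho<|\pi|^p$ for all $l$.

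The ring of germs of analytic functions at $0$ is henselian, so the Brauer class and the algebras $L_l$
become constant over it. For small $\rho$ we thus have $A_\rho\cong A\otimes F_\rho$, and the points
$x_l$ are congruent modulo $p$ to those of $y$. Hence small radii are good. In the same way $A_\rho$ is
split for large $\rho$, and large radii are not good. Let $\rho_0$ be the supremum of the $\rho$ such
that every radius in $(0,\rho]$ is good. Rescaling $\tau$, we may assume that $\rho_0=1$. We will show
that all radii close to $1$ are good, which is a contradiction.

\textbf{Step 1: the invariants do not move.} Wildness can be tested on the elements of $A_\tau$, and each
of them imposes a closed condition on $\rho$. So $A_1$ is wild.

Take $\theta_l^*$ as in Lemma \ref{lem:cont}, and put $f_l=(\theta_l^*-\theta_l)/\pi^p$. We have
$|f_l|_\rho<1$ for $\rho$ slightly less than $1$. It follows that $|f_l|_1\le1$. If the reduction
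$\bar f_l\in\kappa(\tau)$ is nonzero, then $|f_l|_\rho=\rho^{\ord_0\bar f_l}$ for these $\rho$, so
$\bar f_l$ vanishes at $\tau=0$.

The residual invariants over $F_1$ are therefore $S_l=s_l+\bar f_l$, with $S_l(0)=s_l$. By
\eqref{eq:indep}, the elements $1,S_1,\dots,S_m$ are linearly independent over $\kappa(\tau)^p$. So
Corollary \ref{cor:relations} applies, and Proposition \ref{prop:rigid} gives $\bar f_l=0$. By
continuity,
\begin{equation}\label{eq:small}
 |f_l|_\rho<1\quad\text{for all $\rho$ close to $1$}.
\end{equation}

\textbf{Step 2: the algebra stays wild.} Choose $u_1,\dots,u_m\in A_1$ as in \eqref{eq:u}. By density we
may take them in $A_\tau$. Put $u_0=1$, and consider the polynomial
\[
 \Nrd\Bigl(\sum_{i=0}^mT_iu_i\Bigr)-T_0^p-\sum_{i=1}^m\frac{\theta_i}{\pi^p}\,T_i^p
\]
over $F(\tau)$. By Lemma \ref{lem:wild}, it takes values in $\mm_{F_1}$ at all integral points. The
residue field is infinite, so all its coefficients have norm less than $1$ at $\rho=1$. We also have
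$|\Trd u_i|_1\le|\varepsilon|<|\eta|$.

These finitely many strict inequalities persist for $\rho$ close to $1$. For such $\rho$,
\eqref{eq:indep} gives $|\Nrd\sum t_iu_i|=\max|t_i|^p$ for all $t_i\in F_\rho$. So the $u_i$ form a basis
of $A_\rho$, and $|\Trd\sum t_iu_i|\le|\eta|\max|t_i|$. Thus $A_\rho$ is wild. By Lemma \ref{lem:cont}
and \eqref{eq:small}, the radius $\rho$ is good.
\end{proof}

\subsection{End of the proof and the converse to coprimality}

\begin{thm}\label{thm:main}
Let $C$ be a very general complex curve of genus $g\ge3$. Assume that the prime $p$ divides $h$ exactly
once and that $N\ge4p^2$. Then the unirational variety $\cN$ is not retract rational, and every
generically finite dominant rational map from a projective space to $\cN$ has degree divisible by $p$.
\end{thm}

\begin{proof}
We prove this for every curve whose moduli point is generic over $\mathbb{Q}$. A suitable isomorphism
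$\CC\cong k$ takes such a curve to the curve of Lemma \ref{lem:curve}, so we work with the latter.

Suppose that $\cN$ is retract rational. By Proposition \ref{prop:model}, so is $Y$. The identity of a
dense open subset $U\subset Y$ then factors through an open subset $U'$ of a projective space. Take
$y\in U(F)$ as in Proposition \ref{prop:special}, and join its image in $U'$ to a point of $U'(k)$ by a
line. Mapping this line back to $U$ contradicts Proposition \ref{prop:stuck}.

Suppose next that $\cN$ has a parametrization of degree prime to $p$. Then so has $Y\times\PP^n$ for
some $n$. A point $y$ as above, taken in a small enough open subset of $Y$, lifts to the source of this
parametrization over an extension $F'/F$ of degree prime to $p$. The value group of $F$ is divisible, so
$F'/F$ is unramified. A line joining the lift to a general $k$-point again contradicts
Proposition \ref{prop:stuck}.
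\end{proof}

\begin{cor}\label{cor:iff}
Let $C$ be very general of genus $g\ge3$, let $h$ be squarefree, and let $N\ge4h^2$. Then $\cN$ is
stably rational if and only if $h=1$.
\end{cor}

\begin{proof}
If $h=1$, use Proposition \ref{prop:model}. Otherwise apply Theorem \ref{thm:main} to a prime factor of
$h$.
\end{proof}

For example, take $g=3$ and sixteen bundles of rank two and even degree. Then $\cN$ is fibred in
products of projective spaces over the sixteenth power of the stable locus of the Coble quartic. For a
very general curve it is not stably rational, and it has no parametrization of odd degree. In rank
three, with degrees divisible by three, thirty-six bundles suffice for stable irrationality.

\begin{rmk}\label{rmk:two}
The genus enters only through the formal group $G_0$ of height three, which cannot occur in an abelian
surface. With a group of height two, $\phi(s)$ becomes $s^p-s$. The coefficient $p^2-p$ of
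Lemma \ref{lem:degrees} is then replaced by $0$, and the comparison of slopes yields no contradiction.
This is why the argument says nothing about the curves of genus two considered in \cite{Ngu07}.
\end{rmk}

\end{document}
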